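# Planar flows, perfect matchings and rectangular drawings in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic linear-time algorithm for finding a flow with prescribed supplies and demands in a planar network with bounded integer capacities. It yields linear-time algorithms for perfect matching in planar bipartite graphs, for domino tiling of regions with holes, and for rectangular and rectilinear drawing of plane graphs of maximum degree four. The best previous bound for these problems was $O(n\log n)$.

For polynomially bounded integer data, we also solve planar shortest paths with negative lengths in $O(n\log\log n)$ time, and directed planar maximum $st$-flow in $O(n(\log\log n)^2)$ expected time. The previous bound for both was again $O(n\log n)$.

## 1. Introduction

### Previous results

Alegría et al. [ADD+] test whether a graph of maximum degree four has a rectangular drawing by solving a planar flow problem, in $O(n\log^3 n)$ time per embedding. This flow formulation goes back to Tamassia [Tam], and it is the bottleneck in several basic drawing problems. Linear time was known in special cases, such as rectangular and rectilinear drawings of graphs of maximum degree three [RNN98, RNN03] and rectilinear drawings of plane series-parallel graphs [DKLO].

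The same flow problem contains perfect matching in planar bipartite graphs, and hence domino tiling. Thurston's classical tiling algorithm [Thu] needs a simply connected region. Thiant [Thi] handles a bounded number of holes in $O(n\log n)$ time.

Miller and Naor [MN] reduced planar flow with prescribed demands to planar shortest paths with negative lengths. The near-linear bounds for the latter problem are as follows, where $W$ bounds the absolute values of integer lengths.

| Authors | Lengths | Time |
|---|---|---|
| Fakcharoenphol, Rao [FR] | real | $O(n\log^3 n)$ |
| Klein, Mozes, Weimann [KMW] | real | $O(n\log^2 n)$ |
| Mozes, Wulff-Nilsen [MW] | real | $O(n\log^2 n/\log\log n)$ |
| Karczmarz [Kar] | integer | $O(n\log(nW))$ |
| Najar, Zabokritskiy [NZ] | real | $O(n\log n)$ |

To our knowledge, the resulting $O(n\log n)$ bound was the best known for all the matching and drawing problems above.

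For maximum $st$-flow in directed planar graphs the best bound is $O(n\log n)$ [BK, Eri]. Faster algorithms are known in special cases, including undirected graphs [INSW] and networks of total capacity $O(n)$ [EK].

### New results

We use a word RAM in which input numbers and indices fit in a word. Here $n$ counts vertices and edges together.

**Theorem 1.** Given a planar network with integer vertex demands and integer bounds $\ell(e)\le c(e)$ on the flow through each arc, one can find an integer feasible flow, or report that none exists, in deterministic time
$$O\Big(n+\sum_e \big(c(e)-\ell(e)\big)\Big).$$

**Corollary 2.** The following problems can be solved in deterministic $O(n)$ time.

1. Finding a perfect matching, or any spanning subgraph with prescribed degrees, in a planar bipartite graph. This includes domino and lozenge tiling of $n$-cell regions with any number of holes.
2. Finding an embedding-preserving rectangular, inner-rectangular or rectilinear drawing of a connected plane graph of maximum degree four.
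3. Testing whether a connected plane digraph has an embedding-preserving upward drawing.

**Theorem 3.** In a planar digraph with integer lengths in $[-W,W]$, one can compute single-source distances, or report that a negative cycle exists, in deterministic $O(n\log\log(nW))$ time.

**Theorem 4.** A maximum $st$-flow in a planar digraph with integer capacities at most $U$ can be computed by a Las Vegas algorithm in $O(n(\log\log(nU))^2)$ expected time.

### Method

As in [INSW], we cut the graph into pieces of polylogarithmic size and replace each piece by its boundary distances. The resulting *dense distance graph* [FR] has few vertices, but it can have $\Theta(n)$ arcs. Karczmarz detects negative cycles in such a graph on $N$ vertices in $\tilde O(N^{3/2}\log W)$ time, and asks for a near-linear bound [Kar, §1.1.1].

Section 3 gives such a bound. The key observation is that one round of scaling needs only a factor-two approximation of the lengths, after they have been shifted to be nonnegative. A nonnegative Monge matrix has such an approximation by a sparse digraph, which can be built from few of its entries.

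For Theorem 1 we combine this with a linear-time computation of boundary distances. We apply the resulting reduction twice and finish by table lookup.

## 2. Preliminaries

Each edge $uv$ of a plane graph has two *darts*, $uv$ and $vu$, with integer lengths $w(uv)$ and $w(vu)$. The *width* of the edge is $w(uv)+w(vu)$. A negative width gives a negative cycle, so we assume that widths are nonnegative. Their sum is denoted by $S$, or by $S(G)$.

A potential $p$ on the vertices is *feasible* if all *reduced lengths*
$$w_p(uv)=w(uv)+p(u)-p(v)$$
are nonnegative. A feasible potential exists if and only if there is no negative cycle. Rounding down preserves feasibility, so we take potentials to be integral. Passing to reduced lengths preserves widths and shortest paths.

Given a feasible potential in a connected graph with $m$ edges, Dijkstra's algorithm takes $O(m\log m)$ time. With an array of buckets it takes $O(m+S)$ time, because reduced distances lie in $[0,S]$.

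When seeking a feasible potential we may assume that the graph is connected and simple. We check and delete loops, and among parallel darts we keep the shortest. This does not increase $S$.

We use the following known results.

**(F1)** [Li; independently HJS; with randomization, BNW] In any digraph with $m$ vertices and arcs and integer lengths in $[-W,W]$, one can compute single-source distances or detect a negative cycle in deterministic $m\log^{O(1)}(mW)$ time.

**(F2)** [KMS] Let $r\le n$ exceed a fixed constant. In $O(n)$ time, the edges of an $n$-vertex plane triangulation can be covered by $O(n/r)$ subgraphs, called regions. Each region has at most $r$ vertices. It shares $O(\sqrt r)$ of them with other regions, and these lie on $O(1)$ of its faces.

**(F3)** [Kle] In a plane graph with $m$ edges and nonnegative lengths, all distances among $k$ vertices of one face can be computed in $O((m+k^2)\log m)$ time.

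**(F4)** [NZ, Theorem 7.1 and §7] In a planar digraph of size $m$, one can compute a feasible potential or report a negative cycle in deterministic $O(m\log m)$ time.

Theorem 1 uses only (F1) and (F2). Theorems 3 and 4 use the recent result (F4) only on graphs of polylogarithmic size. Using [KMW] in its place costs one more $\log\log$ factor, and both bounds remain $o(n\log n)$ for polynomially bounded data.

**Lemma 5** [MN]. Finding a feasible flow in a planar network reduces in linear time to finding a feasible potential in the dual graph. The edge dual to $e$ has width $c(e)-\ell(e)$.

*Proof.* Assume that the network is connected and that the demands sum to zero. Route the demands on a spanning tree, ignoring the bounds, to obtain a flow $f_0$. The flows that meet the demands are $f_0$ plus a circulation. Hence they have the form
$$f(e)=f_0(e)+p(L_e)-p(R_e),$$
where $p$ is a function on the faces and $L_e,R_e$ are the faces to the left and right of $e$. Give the dual dart $R_eL_e$ length $c(e)-f_0(e)$, and give its reverse length $f_0(e)-\ell(e)$. Then $f$ respects the bounds exactly when $p$ is feasible. ∎

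## 3. Negative cycles in unions of Monge matrices

A matrix $M$ is *Monge* if
$$M[a,b]+M[a',b']\le M[a,b']+M[a',b]\qquad\text{whenever } a\le a' \text{ and } b\le b'.$$
This property is preserved by adding constants to rows and columns, and by taking nonnegative linear combinations. Throughout this section, a matrix is given by constant-time access to its entries.

Chang et al. [CGMW] give exact sparse emulators for unit-Monge matrices, and Gorbachev [Gor] approximates Monge matrices by Monge matrices with sparse cores. We need the following related statement.

**Lemma 6.** Let $M$ be a Monge matrix with $k$ rows and columns in total and integer entries in $[0,W]$, where $W\ge2$. In $O(k\log^2k\log W)$ time one can build a digraph with integer lengths in $[0,W]$, having a source for each row $a$ and a sink for each column $b$, such that
$$M[a,b]\le \operatorname{dist}(a,b)\le 2M[a,b].$$

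*Proof.* Let $i$ be the middle row, and let $M[i,j]$ be a smallest entry of that row. For $a\le i$ and $b\ge j$, write $M[a,b]=F_a(b)+g(b)$, where
$$g(b)=M[i,b]-M[i,j],\qquad F_a(b)=M[a,b]-M[i,b]+M[i,j].$$
The choice of $j$ gives $g(b)\ge0$. The Monge inequality says that $F_a$ is nondecreasing. Also $F_a(j)=M[a,j]\ge0$.

For this block, build the following gadget.

- For each $b\ge j$, create a vertex $z_b$ and an arc $z_b\to b$ of length $g(b)$.
- For each $b>j$, add an arc $z_b\to z_{b-1}$ of length $0$.
- For each $a\le i$, use binary search to split the columns $b\ge j$ into $O(\log W)$ intervals, according to which of $\{0\},[1,2),[2,4),\dots$ contains $F_a(b)$. For the last column $c$ of each interval, add an arc $a\to z_c$ of length $F_a(c)$.

Every path from $a$ to $b$ in the gadget has length $F_a(c)+g(b)$ for some $c\ge b$. This is at least $M[a,b]$. When $c$ ends the interval containing $b$, it is at most $2M[a,b]$.

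Treat the block $a\ge i$, $b\le j$ symmetrically, by reversing both orders. Then recurse on the two remaining blocks, $(a<i,\ b<j)$ and $(a>i,\ b>j)$.

Different gadgets share only sources and sinks, so every path stays in one gadget. The recursion has depth $O(\log k)$, and the subproblems at one depth have disjoint rows and disjoint columns. The time bound follows. ∎

A *Monge system* on a vertex set $X$ is a list of Monge matrices whose rows and columns are labelled by elements of $X$. Labels may repeat. Each entry is regarded as an arc of that length from its row label to its column label. The *size* of the system is $|X|$ plus the total number of rows and columns.

**Theorem 7.** Given a Monge system of size $N$ with integer entries in $[-W,W]$, one can compute a feasible potential or report a negative cycle in deterministic $N\log^{O(1)}(NW)$ time.

*Proof.* Let $w(e)$ be the length of arc $e$. Put $K=|X|+1$ and $\hat w=Kw$. We maintain an integer potential $p$ and a power of two $L$ such that
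$$\hat w_p(e)\ge -L\quad\text{for every arc } e. \tag{1}$$
Initially $p=0$, and $L$ is the least power of two that is at least $KW$.

*Halving $L$.* Suppose $L\ge2$. The matrices with entries $\hat w_p(e)+L$ are nonnegative and Monge. Apply Lemma 6 to each of them. Form a digraph $Y$ from the disjoint union of the results and the set $X$, by adding

- an arc of length $-L$ from each $u\in X$ to every row labelled $u$, and
- an arc of length $0$ from every column labelled $v$ to $v\in X$.

A passage from $u$ to $v$ through one of the digraphs of Lemma 6 has length at least $\hat w_p(e)$ for some arc $e$ from $u$ to $v$. A negative cycle of $Y$ must visit $X$, so it yields a negative closed walk in the system.

Add a source with zero-length arcs to all vertices of $Y$, and apply (F1). If there is a negative cycle, stop. Otherwise we obtain distances $q$ with $-|X|L\le q\le0$. For every arc $e$ from $u$ to $v$ in the system, Lemma 6 gives
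$$q(v)-q(u)\le -L+2(\hat w_p(e)+L)=2\hat w_p(e)+L.$$
The right-hand side is even, so
$$\lfloor q(v)/2\rfloor-\lfloor q(u)/2\rfloor\le \hat w_p(e)+L/2.$$
Thus (1) holds with $p+\lfloor q/2\rfloor$ in place of $p$ and $L/2$ in place of $L$.

*Rounding.* After $O(\log(NW))$ rounds we have $L=1$. Then $p(v)-1\le p(u)+Kw(e)$ for every arc $e$ from $u$ to $v$. Since $K>|X|$, we can add a constant to $p$ so that none of its values is divisible by $K$. Then
$$\lfloor p(v)/K\rfloor=\lfloor (p(v)-1)/K\rfloor\le\lfloor p(u)/K\rfloor+w(e),$$
so $\lfloor p/K\rfloor$ is feasible.

All numbers have magnitude $(NW)^{O(1)}$, so each round takes $N\log^{O(1)}(NW)$ time. ∎

## 4. Distances around a face

The next lemma is a version of the multiple-source shortest-path algorithm of Eisenstat and Klein [EK]. We need to allow zero and asymmetric lengths and to output a distance table, so we include a proof. The analysis uses winding numbers, in the spirit of [Eri].

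**Lemma 8.** Let $H$ be a connected plane graph with $m$ edges and nonnegative integer dart lengths of sum $S$. All distances among $k$ vertices of one face can be computed in $O(m+S+k^2)$ time.

*Proof.* **Preparation.** Assume that $k\ge2$ and that the face is the outer face. In that face, attach a pendant vertex to each given vertex, with length $1$ in both directions. Call the new vertices $t_1,\dots,t_k$ in counterclockwise order, and put $t_{k+1}=t_1$. It suffices to find the distances among them.

Add *auxiliary* edges, with darts $a_i=t_it_{i+1}$, forming a counterclockwise cycle that bounds the new outer face. All other edges are *real*. Distances always refer to real edges only.

Contract each strong component of the zero-length real darts, and delete loops. This preserves the required distances. Now every real directed cycle has positive length.

**Trees.** Let $T$ be a spanning tree. For a dart $d$ on a non-tree edge, let $C_d$ be its fundamental cycle, oriented along $d$. Call $d$ *positive* if $C_d$ is counterclockwise. Each non-tree edge has exactly one positive dart. Darts on tree edges are not positive.

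The non-tree edges form a spanning tree of the dual. We root it at the outer face and store it by parent pointers. A positive dart has the child face on its left and the parent face on its right.

An *exchange* inserts a positive dart $d$ into $T$ and removes another edge $e$ of $C_d$. In the dual tree, it reverses the path from the face of $e$ inside $C_d$ up to $\operatorname{left}(d)$. Its cost is $O(1)$ plus the number of reversed pointers.

**The initial tree.** Compute $h=\operatorname{dist}(t_1,\cdot)$. Call a real dart $d$ *tight* if $w_h(d)=0$. The tight darts form an acyclic digraph. Let $T^0$ be its depth-first search tree from $t_1$, where the darts leaving a vertex are scanned counterclockwise starting from the parent edge. At the root, the scan starts from the outer face.

We claim that no tight dart is positive for $T^0$. Let $d=uv$ be a tight dart on a non-tree edge. By acyclicity, the search has finished $v$ when it scans $d$. Let $z\neq v$ be the lowest common ancestor of $u$ and $v$. Let $d_1$ be the tree dart leaving $z$ towards $v$, and let $d_2$ be the dart of $C_d$ leaving $z$. Then $d_1$ is scanned before $d_2$.

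The parent edge of $z$, or the outer face if $z$ is the root, lies outside $C_d$. So the inside of $C_d$ at $z$ is the counterclockwise angle from $d_1$ to $d_2$. This angle is on the right of $d_2$. Hence $C_d$ is clockwise, proving the claim.

**The sweep.** We maintain a rooted spanning tree $T$, initially $T^0$, and an implicit potential $h$. We store the *slacks* $w_h(d)$ explicitly, taking $w=0$ on auxiliary darts. The invariant is that real darts have nonnegative slack, and that real tree darts directed away from the root have slack zero. Auxiliary slacks may have either sign.

There are $k$ phases. At the start of phase $i$, the tree is rooted at $t_i$ and has only real edges. Thus $h-h(t_i)=\operatorname{dist}(t_i,\cdot)$. The auxiliary slacks are $h(t_j)-h(t_{j+1})$, so they give row $i$ of the distance table in $O(k)$ time.

The dart $a_i$ is positive, since the outer face is on its right. Exchange it for the parent edge of $t_{i+1}$. Call the current descendants of $t_{i+1}$, including itself, *red*. Call all other vertices *blue*.

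The non-tree darts from red to blue are those whose fundamental cycles traverse $a_i$ forwards. They are therefore positive, and they form the dual tree path from $\operatorname{left}(a_i)$ to the outer face. This path contains a real dart, since $H$ is connected. Only its last dart is auxiliary.

Repeatedly look for the first real dart $uv$ of slack zero on this path, and act as follows.

- If there is none, decrease $h$ by one on the red vertices. That is, decrement the slacks along the path and increment those of the reverse darts.
- If $v\ne t_i$, exchange $uv$ for the parent edge of $v$.
- If $v=t_i$, exchange $uv$ for $a_i$, make $t_{i+1}$ the root, and end the phase.

Each step preserves the invariant. Steps of the second kind enlarge the red set, and only finitely many steps of the first kind can occur in a row. So each phase ends.

**Each dart stops being positive at most once.** Treat walks as formal sums of darts, with reversal as negation. Write $\operatorname{wind}(C,f)$ for the winding number of a closed sum $C$ around a face $f$.

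When the root is $t_i$, for $1\le i\le k+1$, let $R_v$ be $a_1+\dots+a_{i-1}$ plus the tree path from the root to $v$. Let $R_v^0$ be its initial value, and define
$$\omega(v,f)=\operatorname{wind}(R_v-R_v^0,\ f).$$
An exchange that inserts $d$ changes each $R_v$ by $0$ or by $C_d$. This includes the exchange that moves the root. Since $d$ is positive, $\omega(v,f)$ never decreases. It starts at $0$.

After phase $k$ we have $R_v=a_1+\dots+a_k+Q$, where $Q$ is a shortest path from $t_1$ to $v$. The difference $Q-R^0_v$ is the sum of the fundamental cycles, with respect to $T^0$, of the non-tree darts of $Q$. These darts were tight initially, so all these cycles are clockwise. The auxiliary cycle has winding number at most $1$. Hence $\omega(v,f)\le1$ at the end, and each $\omega(v,f)$ increases at most once.

For a dart $d=uv$ with left face $f$, the number $\operatorname{wind}(R_u+d-R_v,\ f)$ is $1$ if $d$ is positive and $0$ otherwise. This number equals its initial value plus $\omega(u,f)-\omega(v,f)$. It therefore decreases at most once, as claimed.

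**Running time.** Every exchange and every pointer reversal makes some dart stop being positive. Their total cost is $O(m+k)$.

Each real dart is positive during at most two time intervals. Its slack is decremented only in these intervals, and it never increases within them. The slack always lies between $0$ and the width of the edge. Hence all steps of the first kind cost $O(S+k)$ in total.

Finally, keep the scanned prefix of the dual path on a stack. An exchange reverses a suffix of this prefix. Pop that suffix and resume the scan. Each scanned dart can then be charged to a slack decrement, a pointer reversal or an exchange. Adding $O(k^2)$ for the output gives the bound. ∎

## 5. Pieces

In this section $G$ is a simple connected plane graph with $n$ vertices and lengths in $[-W,W]$.

**Lemma 9.** Let $r<n$ exceed a fixed constant. In $O(n)$ time the edges of $G$ can be partitioned into connected subgraphs, called *pieces*, with at most $r$ vertices each, so that the following holds. Call a vertex a *terminal* if it lies in more than one piece. The $k_P$ terminals of each piece $P$ lie on $O(1)$ faces of $P$, and
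$$\sum_P k_P=O(n/\sqrt r),\qquad \sum_P k_P^2=O(n).$$

*Proof.* Triangulate $G$ and apply (F2). Assign each original edge to one region containing it, and discard the added edges. The pieces are the connected components of the edge sets assigned to the regions.

Pieces from the same region are vertex-disjoint. Their terminals are therefore among the $O(\sqrt r)$ vertices that the region shares with other regions. This gives both sums. Every face of a region is contained in a face of each of its pieces, which gives the bound on faces. ∎

A Monge system on the terminals of $P$ *represents* $P$ if both of the following hold:

- every entry labelled $(u,v)$ is at least $\operatorname{dist}_P(u,v)$;
- for all distinct terminals $u,v$, some entry labelled $(u,v)$ equals $\operatorname{dist}_P(u,v)$.

The next lemma adapts constructions of [FR] and [MW].

**Lemma 10.** Let $P$ be a piece with $m$ edges, $k$ terminals and a given feasible potential. A Monge system of size $O(k\log(2k))$ representing $P$ can be built in $O((m+k^2)\log(2m))$ time. It can also be built in $O(m+S(P)+k^2)$ time. Its entries have magnitude at most $3rW$.

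*Proof.* Assign each terminal to one of the $O(1)$ faces given by Lemma 9.

*One face.* Compute the distances among the terminals assigned to a face, by applying (F3) or Lemma 8 to the reduced lengths. List these terminals in order around the face, using one occurrence of each. Split the list into halves $I$ and $J$.

For $a<a'$ in $I$ and $b<b'$ in $J$, every path from $a$ to $b$ meets every path from $a'$ to $b'$. Swapping their suffixes shows that
$$\operatorname{dist}(a,b')+\operatorname{dist}(a',b)\le\operatorname{dist}(a,b)+\operatorname{dist}(a',b').$$
So the $I\times J$ distance matrix is Monge once its columns are reversed. The same holds for $J\times I$. Recurse within $I$ and within $J$. The resulting matrices cover all ordered pairs of distinct terminals on this face. They have $O(k\log(2k))$ rows and columns and $O(k^2)$ entries in total.

*Two faces.* Consider each ordered pair $(A,B)$ of distinct faces with assigned terminals. Compute a shortest-path tree $T$ from a vertex $a_0$ on $A$. The non-tree edges form a dual spanning tree. Let $\gamma$ be its path from $A$ to $B$.

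Remove from the sphere a small disc inside $A$ and another inside $B$. Cut the resulting annulus along $\gamma$ to obtain a rectangle, with $A$ at the top and $B$ at the bottom. Glue three copies of this rectangle side by side, calling them layers $-1,0,1$. Delete the half-edges at the two ends.

We call the resulting connected plane graph a *strip*, and write $v^j$ for the copy of $v$ in layer $j$. The strip has at most $3m$ edges and total width at most $3S(P)$. It inherits the feasible potential of $P$. All copies of vertices of $A$ and $B$ lie on its outer face. We claim that, for $a$ on $A$ and $b$ on $B$,
$$\operatorname{dist}_P(a,b)=\min_{j\in\{-1,0,1\}}\operatorname{dist}_{\rm strip}(a^0,b^j). \tag{2}$$

Every path in the strip projects to a walk of the same length in $P$. This proves "$\le$".

Conversely, take a shortest path $Q$ from $a$ to $b$ in $P$. Let $z$ be its first vertex on the tree path $T[a_0,b]$. We may assume that $Q$ follows this tree path from $z$ onwards. Lift $Q$ starting at $a^0$.

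Since $\gamma$ crosses no tree edge, each layer contains a whole copy of $T[a_0,b]$. Extended through $A$ and $B$, this copy separates the left side of the layer from its right side. The lift cannot pass through all of layer $1$ or layer $-1$ without meeting such a copy. So it stays in the strip until it reaches a copy of $z$. After that it uses tree edges and stays in one layer. This proves (2).

Apply the one-face construction in the strip to the vertices $a^0$ and $b^j$, for terminals $a$ assigned to $A$ and $b$ assigned to $B$. Label each copy by its original. By (2), the union of the $O(1)$ systems constructed represents $P$. Each entry is the length of a path with at most $3r$ vertices. ∎

From now on, let
$$r=\lceil\log^C(nW)\rceil$$
for a sufficiently large absolute constant $C$.

**Lemma 11.** Suppose that $r<n$ and that no piece has a negative cycle. Suppose that each piece $P$ is represented by a Monge system of size $O(k_P\log(2k_P))$, with integer entries of magnitude $(nW)^{O(1)}$.

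(a) One can decide in $O(n/\log(nW))$ time whether $G$ has a negative cycle.

(b) If it has none, then from feasible potentials of the pieces one can compute a feasible potential of $G$ in $O(n\log r)$ time, and also in $O(n+S)$ time.

*Proof.* The union of the systems has size $O(n\log r/\sqrt r)$. For large enough $C$, Theorem 7 processes it in $O(n/\log(nW))$ time. A negative cycle in the union gives a negative closed walk in $G$.

Otherwise we obtain a potential $p$ on the terminals such that
$$p(v)-p(u)\le\operatorname{dist}_P(u,v) \tag{3}$$
for all terminals $u,v$ of each piece $P$. Every piece has a terminal, since $G$ is connected and $r<n$. For $v\in P$ define
$$p_P(v)=\min\{p(t)+\operatorname{dist}_P(t,v): t\text{ a terminal of }P\}.$$
This potential is feasible on $P$, and by (3) it agrees with $p$ on the terminals. The potentials $p_P$ therefore combine into a feasible potential of $G$. This proves (a).

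For (b), let $\varphi$ be the given feasible potential of $P$. We compute $p_P-\varphi$ by one run of Dijkstra's algorithm, with lengths $w_\varphi$ and initial labels $p(t)-\varphi(t)$. By (3), these labels differ from one another by at most $S(P)$. So both implementations from Section 2 apply. Summing over the pieces gives the bounds. ∎

## 6. Proofs of Theorems 1 and 3

**Proof of Theorem 1.** By Lemma 5, it suffices to find a feasible potential or report a negative cycle in $O(n+S)$ time. Consider a simple connected instance with $m$ vertices and total width $S'$. We process it in three steps.

1. If $S'\ge m^2$, or if $m$ is below a fixed constant, solve the instance by Bellman–Ford. This takes $O(m^2)=O(m+S')$ time.

2. Otherwise choose a rooted spanning tree, and pass to reduced lengths for which all tree darts directed away from the root have length zero. Every tree path now has length in $[0,S']$. If some dart has length below $-S'$, it closes a negative cycle and we stop. Otherwise all lengths lie in $[-S',2S']$, so we may take $W=2m^2$.

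3. Use Lemma 9 to split the instance into pieces with $O(\log^C m)$ vertices, and solve the pieces. If one has a negative cycle, stop. Otherwise apply Lemmas 10 and 11.

Apart from solving the pieces, these steps take time
$$O\Big(m+S'+\sum_P\big(|E(P)|+S(P)+k_P^2\big)\Big)=O(m+S').$$

Apply this procedure to the input, and then once more to each of its pieces. Pieces partition the edges, so the two levels cost $O(n+S)$ in total. The instances left to solve have at most $\tau=O((\log\log n)^C)$ vertices each.

Apply steps 1 and 2 to these instances. Each instance still unsolved has at most $3\tau$ edges and lengths of magnitude at most $2\tau^2$. Its edge list can be encoded in $O(\tau\log\tau)=o(\log n)$ bits, in time linear in its size.

There are only $n^{o(1)}$ possible codes. We solve all of them in advance by Bellman–Ford, in $o(n)$ total time. Each remaining instance is then solved by copying its answer from this table. ∎

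**Proof of Theorem 3.** Give every missing reverse dart length $nW$. This creates no negative cycle and changes $\log(nW)$ by only a constant factor.

If $r\ge n$, apply (F4) directly. Otherwise apply Lemma 9, solve each piece by (F4), and apply Lemmas 10 and 11 with their logarithmic time bounds. In both cases the time is $O(n\log r)=O(n\log\log(nW))$.

Given the feasible potential, distances in the original digraph follow from the linear-time planar algorithm for nonnegative lengths [HKRS]. ∎

## 7. Maximum flow: proof of Theorem 4

Assume that the network is connected. In the proof of Lemma 5, let $f_0$ send $\lambda$ units along a fixed undirected path from $s$ to $t$. A flow of value $\lambda$ exists exactly when the dual has no negative cycle under lengths
$$w^\lambda(d)=w^0(d)+\lambda\pi(d),\qquad\text{where } w^0(d)\ge0 \text{ and } \pi(d)\in\{-1,0,1\}.$$
Call such a value $\lambda$ *feasible*. We seek the largest feasible value $\lambda^*$. It is an integer smaller than $\Lambda=nU+1$.

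Make the dual simple by subdividing each edge twice, giving length zero to two of its three parts. Put $W=U+\Lambda$ and choose $r$ as in Section 5. If $r>n^\delta$ for a small constant $\delta>0$, the $O(n\log n)$ algorithm of [BK] already meets our bound. Otherwise fix the pieces of Lemma 9.

Theorem 3 tests one value of $\lambda$ in $O(n\log r)$ time. We show that after $O(\log r)$ such tests, all further tests are much cheaper.

**Breakpoints.** For a piece $P$, let $\lambda_P$ be the largest real $\lambda\in[0,\Lambda]$ for which $P$ has no negative cycle. On $[0,\lambda_P]$, each distance $\operatorname{dist}^\lambda_P(u,v)$ is concave and piecewise linear in $\lambda$. Its slopes are integers in $[-r,r]$, so it has at most $2r$ breakpoints.

Let $B_P$ list the floors and ceilings of $\lambda_P$ and of all these breakpoints, padded with zeros to length $5r^3$. Any one list can be computed in $r^{O(1)}$ time. Indeed, dynamic programming finds, for all $u,v,j$, the least $w^0$-length of a walk from $u$ to $v$ with at most $r$ darts and slope $j$. We compute a list only when it is sampled.

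**Stage 1.** Maintain a feasible integer $\alpha$ and an infeasible integer $\beta$, initially $0$ and $\Lambda$. A list entry is *live* if it lies strictly between them. Let $\rho$ be the fraction of all list entries that are live.

In one round, draw $r^6$ independent uniform entries, each by choosing a piece and a position in its list. If any is live, test the first live one, and use it to replace $\alpha$ or $\beta$.

If $\rho\ge r^{-6}$, a live entry is drawn with probability at least $1/2$. The first such entry is uniform among the live entries. Suppose that $x$ live entries are feasible and $y$ are infeasible. The expected number of live entries that the test removes is at least
$$\frac{x^2+y^2}{2(x+y)}\ge\frac{x+y}{4}.$$
Whatever the value of $\rho$, the new fraction $\rho'$ therefore satisfies
$$\mathbb E[\rho'\mid\rho]\le\tfrac78\rho+\tfrac18r^{-6}.$$
After $O(\log r)$ rounds we have $\mathbb E[\rho]\le2r^{-6}$.

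Call a piece *bad* if its list still has a live entry, and *good* otherwise. The expected number of bad pieces is $O(n/r^3)$. The tests in this stage take $O(n\log^2r)$ time. The sampling takes $r^{O(1)}=O(n)$ time, if $\delta$ is small enough.

**Stage 2.** Keep $\alpha$ and $\beta$ fixed from now on. Test $\mu=\alpha+1$. If it is infeasible, then $\lambda^*=\alpha$. Otherwise $\alpha<\mu<\beta$, and every real number in $(\alpha,\beta)$ has its floor or its ceiling in $(\alpha,\beta)$.

Let $P$ be a good piece. Then neither $\lambda_P$ nor any breakpoint of $P$ lies in $(\alpha,\beta)$. Since $\lambda_P\ge\mu$, it follows that $\lambda_P\ge\beta$ and that all distances in $P$ are affine functions on $[\alpha,\beta]$.

Build the strips of Lemma 10 for $\lambda=\mu$. Keeping these strips fixed, compute each matrix of that lemma at $\alpha$ and at $\beta$, obtaining $M^\alpha$ and $M^\beta$. By (F3) and (F4), this takes $O(n\log r)$ time for all good pieces together. For $\lambda\in[\alpha,\beta]$ define
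$$M^\lambda=\frac{(\beta-\lambda)M^\alpha+(\lambda-\alpha)M^\beta}{\beta-\alpha}.$$
These matrices are Monge, and each entry can be evaluated in constant time. We claim that they represent $P$ at $\lambda$.

Each entry is at least the corresponding distance at $\alpha$ and at $\beta$. Since both are affine, this holds throughout the interval.

For distinct terminals $u,v$, Lemma 10 at $\mu$ gives an entry realized by a path, in $P$ or in a strip, of length $\operatorname{dist}^\mu_P(u,v)$. The length of this path minus $\operatorname{dist}^\lambda_P(u,v)$ is affine and nonnegative on $[\alpha,\beta]$. It vanishes at the interior point $\mu$, so it vanishes identically. Hence that entry equals the distance at $\alpha$ and at $\beta$, and so at every $\lambda$ between them. This proves the claim.

Now find $\lambda^*$ by binary search, using $O(\log(nU))$ tests. In each test, process the bad pieces from scratch by (F4) and Lemma 10, in $O(r\log r)$ time per piece. Use the matrices $M^\lambda$ for the good pieces. Multiply all lengths and entries by $\beta-\alpha$ to make them integral, and apply Lemma 11(a).

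Apart from the bad pieces, each test costs $O(n/\log(nW))$. The whole binary search therefore takes $O(n)$ expected time. One last potential computation at $\lambda^*$ gives the flow. The total expected time is $O(n\log^2r)$, and the answer is always correct. ∎

## 8. Matchings and drawings: proof of Corollary 2

**Matchings.** Direct all edges from one side of the bipartite graph to the other, with bounds $0$ and $1$. Use the prescribed degrees as supplies and demands, and apply Theorem 1. A domino or lozenge tiling is a perfect matching in the adjacency graph of the cells.

**Orthogonal drawings.** A planar drawing is *rectilinear* if every edge is a horizontal or vertical segment. It is *inner-rectangular* if, in addition, all inner faces are rectangles. It is *rectangular* if the outer boundary is a rectangle too.

We use Tamassia's theorem [Tam; DETT, Ch. 5]. Assign to each corner of a connected plane graph a value in $\{1,2,3,4\}$. These values are the angles, in units of $90^\circ$, of a rectilinear drawing if and only if they sum to

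- $4$ around each vertex,
- $2|f|-4$ in each inner face $f$, and
- $2|f|+4$ in the outer face $f$,

where $|f|$ is the number of corners of $f$. Given such an assignment, a grid drawing can be constructed in linear time.

Form a network with a node for each vertex and each face, and with an arc from vertex to face for each corner. This network is planar and has size $O(n)$. The valid assignments are exactly its integer flows with bounds $[1,4]$ and the supplies and demands listed above.

For inner-rectangular drawings, restrict the inner corners to $[1,2]$. For rectangular drawings, also restrict the outer corners to $[2,3]$, as in [ADD+]. In each case $c(e)-\ell(e)\le3$ for every arc, so Theorem 1 takes $O(n)$ time.

**Upward drawings.** We use the characterization of Bertolazzi et al. [BDLM]. First, the digraph must be acyclic, and the incoming edges must be consecutive around each vertex. Both conditions can be checked in linear time.

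Let $2n_f$ be the number of corners of a face $f$ at which both edges enter or both edges leave. Under these two conditions, an upward drawing exists if and only if the sources and sinks can be assigned to incident faces so that each inner face $f$ receives $n_f-1$ of them and the outer face $f$ receives $n_f+1$. This is a prescribed-degree problem in a planar bipartite graph. ∎

When the embedding is not fixed, the rectangular drawing algorithm of [ADD+] tests $O(n)$ embeddings in general, and at most four for the graphs it calls flat. Corollary 2 improves its running times from $O(n^2\log^3n)$ and $O(n\log^3n)$ to $O(n^2)$ and $O(n)$, respectively. Linear time for general variable-embedding instances is not settled here. Neither is linear-time bend minimization, which is a minimum-cost flow problem.
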